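\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\al{\alpha}
\def\ka{\kappa}
\def\cW{\mathcal{W}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\bv{\mathbf{v}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title{Gaussian speckle and saturation of scintillation in waveguides and turbulent media with power-law spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study paraxial waves that travel far in a random medium with a power-law spectrum. Examples are Kolmogorov turbulence and three-dimensional waveguides with a self-affine boundary. The mode amplitudes solve It\^o-Schr\"odinger equations driven by one Brownian field, whose structure function is proportional to $|x|^\al$, with $0<\al<2$. Such a medium has no correlation length, and we make no weak-coupling assumption. We prove the two classical predictions for the regime of strong fluctuations. First, the amplitudes converge at long range, with all their moments, to independent circular Gaussian fields. Second, the scintillation index approaches one at an explicit algebraic rate, for $\al>1$ in two or more cross-range dimensions and for $\al>3/2$ in one. For a plane wave in Kolmogorov turbulence this is the Gochelashvily--Shishov law $S\approx 1+0.86\,(\sigma_R^2)^{-2/5}$, where $\sigma_R^2$ is the Rytov variance.
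\end{abstract}

\section{Introduction}

We consider time-harmonic waves in the white-noise paraxial approximation, with range $Z>0$ and cross-range $X\in\RR^d$. The field is carried by $N$ modes, with amplitudes that satisfy
\begin{equation}\label{eq:model}
da_j=\frac{i}{2\beta_j}\Delta_X a_j\,dZ+i g_j\,a_j\circ d\mathcal B(Z,X),\qquad j=1,\dots,N .
\end{equation}
All the equations are driven by the same real Gaussian field $\mathcal B$, which is Brownian in $Z$. Borcea and Garnier \cite{BG} obtained this system, with $d=1$, for a three-dimensional waveguide with a random top boundary. There $\beta_j>0$ are the mode wavenumbers, and the couplings $g_j>0$ increase strictly with $j$. With $d=2$ and $N=1$, equation \eqref{eq:model} is the standard model of a light beam in the atmosphere \cite{AP,FS}.

We take a medium with the power-law structure function
\begin{equation}\label{eq:structure}
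\EE\big[(\mathcal B(Z,X)-\mathcal B(Z,X'))^2\big]=2\sigma^2 Z\,|X-X'|^\al,\qquad 0<\al<2 .
\end{equation}
Kolmogorov turbulence has $\al=5/3$. A self-affine boundary with Hurst exponent $H<1/2$ gives $\al=1+2H$.

Our goal is to describe the field at long range. Two predictions have been in use since the 1970s. The first is that the field becomes a circular complex Gaussian, so that the intensity has an exponential distribution \cite{Da,Ya}. The second concerns the scintillation index $S$, which is the variance of the intensity divided by its squared mean. Perturbation theory gives $S\approx\sigma_R^2$, a quantity that grows without bound with the range. The measured index saturates instead. For a plane wave in Kolmogorov turbulence, Gochelashvily and Shishov \cite{GSh,PBGS} predicted that
\begin{equation}\label{eq:law}
S\approx 1+0.86\,(\sigma_R^2)^{-2/5},\qquad \sigma_R^2\to\infty .
\end{equation}
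Both predictions come from formal expansions. We prove them in Theorems \ref{th:gauss} and \ref{th:sat}. To our knowledge, even the boundedness of $S$ had not been proved for the media \eqref{eq:structure}.

The closest rigorous results are for the scintillation regime, a weak-coupling scaling of a medium with bounded and integrable covariance. In that regime Garnier and S{\o}lna \cite{GS} proved the Gaussian summation rule for fourth moments. Gu and Komorowski \cite{GK} proved Gaussian limits for the Fourier modes, and Bal and Nair \cite{BN1,BN2} proved the Gaussian limit of the field with all its moments. These arguments need a finite variance of $\mathcal B$, which is not available under \eqref{eq:structure}. Gaussian stationary states were studied in \cite{FPS}. The fourth moments in \cite{BG} are calculated with a quadratic expansion of the covariance. This corresponds to $\al=2$, where the field need not become Gaussian \cite{DP}.

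Our method starts from a bound on all the moments of the propagator, proved without any expansion. We follow Nash's approach to heat kernels \cite{Na}, which has a quantum version for one particle \cite{DPR}. The two inputs are a form of local nondeterminism \cite{Pi} and an elementary transport estimate in the spirit of velocity averaging \cite{GLPS}. High frequencies of the medium are treated separately, as large jumps are in heat kernel estimates \cite{BGK}. With this bound, the Gaussian limit reduces to a self-averaging property of the type studied in \cite{Ba}, and \eqref{eq:law} reduces to estimating the residuals of explicit trial functions.

Section \ref{sec:model} gives the scaling and the moment equations, and section \ref{sec:stat} states the results. The bounds on the propagator are in section \ref{sec:bounds}. We use them for the Gaussian limit in section \ref{sec:gauss} and for the saturation law in section \ref{sec:fourth}. Section \ref{sec:sum} is a summary, and two appendices contain the auxiliary estimates.

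\section{Wave propagation in power-law media}\label{sec:model}

\subsection{The long range scaling}
Let
\[
\Psi(x)=|x|^\al=\int_{\RR^d}(1-\cos\ka\cdot x)\,\Phi(\ka)\,d\ka,\qquad
\Phi(\ka)=\frac{c_{d,\al}}{|\ka|^{d+\al}},\qquad
c_{d,\al}=\frac{\al\,2^{\al-1}\Gamma(\frac{d+\al}2)}{\pi^{d/2}\,\Gamma(1-\frac\al2)} .
\]
We observe the waves at range $Z_o$. We measure range in units of $Z_o$, and cross-range in units of the decoherence length $(\sigma^2Z_o)^{-1/\al}$. The system becomes
\begin{equation}\label{eq:scaled}
du_j=\frac{i\la}{2\beta_j}\Delta u_j\,dz+ig_ju_j\circ dB(z,x),\qquad 0\le z\le1,\qquad \la=\sigma^{4/\al}Z_o^{1+2/\al}.
\end{equation}
Thus $\la\to\infty$ is the long range limit in a fixed medium. The field varies on the unit scale and spreads over distances of order $\la$.

A real medium has an inner and an outer scale. We model them by
\begin{equation}\label{eq:cov}
\EE[B(z,x)B(z',x')]=\min\{z,z'\}\int e^{i\ka\cdot(x-x')}\Phi_m(\ka)\,d\ka,\qquad \Phi_m=\Phi\,1_{\{1/m\le|\ka|\le m\}},\quad m\ge\la ,
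\end{equation}
and define $\Psi_m$ from $\Phi_m$ as above. The pure power law is the limit $m\to\infty$. No constant in this paper depends on $m$.

\subsection{The random propagator}
The field $B$ is smooth and stationary in $x$. Equation \eqref{eq:scaled} has a unitary propagator $U_j(z,s)$ on $L^2(\RR^d)$, with independent increments \cite{DP}, which also acts on plane waves. When we consider a single mode we drop the index and set $\beta=g=1$. This only rescales $x$ and $\la$ by constants.

We write $\|\cdot\|$ and $\br{\cdot,\cdot}$ for the norm and inner product of $L^2$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Also $\br{x}=(1+|x|^2)^{1/2}$. By time reversal, $U(z,s)^*\varphi$ has the law of the complex conjugate of $U(z-s,0)\bar\varphi$.

We use two standard identities, written with $T_{y,\ka}\psi(x)=e^{i\ka\cdot x}\psi(x-y)$. The first is Galilean invariance. Up to a deterministic phase,
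\begin{equation}\label{eq:gal}
U(z,s)\,T_{y,\ka}=T_{y+\la(z-s)\ka,\,\ka}\,\widetilde U(z,s),
\end{equation}
where $\widetilde U$ is driven by the increments of $B$ translated along a deterministic line. Since $B$ is white in $z$ and stationary in $x$, $\widetilde U$ has the law of $U$. The second identity gives the second moments. For a bounded operator $O$,
\begin{equation}\label{eq:second}
\EE\br{U(z,0)\psi,\,O\,U(z,0)\psi}=\EE\br{\psi_z,O\psi_z},\qquad \psi_z=T_{Y,K_z}e^{i\la z\Delta/2}\psi,\quad Y=\la\int_0^zK_s\,ds ,
\end{equation}
where $K$ is the compound Poisson process with L\'evy measure $\Phi_m(\ka)d\ka$.

\subsection{The moment equations}
Let $w_1,\dots,w_n$ be solutions for the modes $j_1,\dots,j_n$, or conjugates of such solutions. Put $\epsilon_i=1$ in the first case and $\epsilon_i=-1$ in the second, and call $e_i=\epsilon_ig_{j_i}$ the charge of $w_i$. By It\^o's formula, $\rho=\EE\prod_iw_i(z,x_i)$ satisfies
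\begin{equation}\label{eq:moment}
\partial_z\rho=\frac{i\la}2\sum_i\frac{\epsilon_i}{\beta_{j_i}}\Delta_{x_i}\rho-V\rho,\qquad
V=\frac12\int\Big|\sum_ie_ie^{i\ka\cdot x_i}\Big|^2\Phi_m(\ka)\,d\ka .
\end{equation}
For square integrable data this gives
\begin{equation}\label{eq:energy}
\frac{d}{dz}\|\rho\|^2=-2\|V^{1/2}\rho\|^2 .
\end{equation}

A \emph{pairing} is a partition of $\{1,\dots,n\}$ into pairs of total charge zero. The $g_j$ are positive and distinct, so each pair consists of a solution and a conjugate solution for the same mode.

\section{Statistics of the wave field}\label{sec:stat}

\subsection{The Gaussian limit}
We allow two kinds of sources. A \emph{broad beam} is $u_j(0,x)=f_j(x/\la)$, with $f_j$ a constant plus a Schwartz function. A \emph{narrow beam} is $u_j(0,x)=\la^{d/2}f_j(x)$, with $f_j$ a Schwartz function.

\begin{theorem}\label{th:gauss}
Let $d\ge1$ and $0<\al<2$, and let each mode start from a broad or a narrow beam.
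\begin{enumerate}
\item[(i)] For each $p<\infty$, the moments $\EE|u_j(1,x)|^p$ are bounded uniformly in $x$, in large $\la$, and in $m\ge\la$. For a plane wave the bound holds at all ranges $z\in[0,1]$.
\item[(ii)] Let $w_i$ be $u_{j_i}$ or its conjugate. As $\la\to\infty$, uniformly in $m\ge\la$ and in $x_1,\dots,x_n$,
\[
\EE\prod_{i=1}^nw_i(1,x_i)-\sum_{\text{pairings }\pi}\ \prod_{\{i,l\}\in\pi}\EE\big[w_i(1,x_i)\,w_l(1,x_l)\big]\longrightarrow0 .
\]
\end{enumerate}
\end{theorem}

The second moments are explicit, so the theorem determines the limit law. For $u_j(0,x)=1$, the fields $u_j(1,\cdot)$ converge in finite-dimensional distributions to \emph{independent} circular Gaussian fields with covariances $\exp(-g_j^2|x-y|^\al)$. In particular $\EE|u_j|^{2n}\to n!$. The modes become independent although they are driven by the same Brownian field. The pressure in the waveguide is a linear combination of the amplitudes, so it is asymptotically Gaussian too.

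\subsection{The scintillation index}
For one mode and $u(0,x)=1$, the mean intensity is one and $S=\EE|u(1,x)|^4-1$.

\begin{theorem}\label{th:sat}
Let $d\ge2$ and $1<\al<2$, or let $d=1$ and $3/2<\al<2$. Then
\[
\lim_{\la\to\infty}\ \limsup_{m\to\infty}\ \big|\la^{2-\al}(S-1)-2v\big|=0,
\]
where
\begin{equation}\label{eq:v}
v=\int_0^1dt\;t^{\al-2}\int_{\RR^d}dK\,\Phi(K)\,|K|^4\exp\Big[-2|K|^\al\Big(1-\frac{\al t}{1+\al}\Big)\Big].
\end{equation}
\end{theorem}

The integral \eqref{eq:v} diverges for $\al\le1$, so a restriction on $\al$ is necessary. Integrating in $K$, we get
\[
v=\frac{c_{d,\al}|\mathbb S^{d-1}|}{\al}\,2^{1-4/\al}\,\Gamma\Big(\frac4\al-1\Big)\int_0^1t^{\al-2}\Big(1-\frac{\al t}{1+\al}\Big)^{1-4/\al}dt .
\]
The Rytov variance is the value of $S$ in first order perturbation theory,
\[
\sigma_R^2=2\int_0^1\!\!\int\Phi(\ka)\big(1-\cos\la t|\ka|^2\big)\,d\ka\,dt
=\frac{4c_{d,\al}|\mathbb S^{d-1}|\,\Gamma(1-\frac\al2)\cos\frac{\pi\al}4}{\al(2+\al)}\,\la^{\al/2}.
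\]
For $d=2$ and $\al=5/3$ we find $2v\approx0.922$ and $\sigma_R^2\approx0.843\,\la^{5/6}$. Hence $(S-1)(\sigma_R^2)^{2/5}$ tends to a constant approximately equal to $0.861$, which is \eqref{eq:law}.

\section{Bounds on the propagator}\label{sec:bounds}

In this section we allow more general spectra. We say that $(\la,\widetilde\Phi)$ is \emph{admissible} if $\la\ge1$, $\widetilde\Phi$ is even and compactly supported, $0\le\widetilde\Phi\le\Phi$, and $\widetilde\Phi=\Phi$ for $\la^{-2/3}<|\ka|<1$. Constants are uniform over admissible pairs.

Propagation over a range $t\le1$ in the medium \eqref{eq:cov} is equivalent to propagation over the unit range with an admissible pair. Indeed, measure $x$ in units of $\ell$, where
\begin{equation}\label{eq:rescale}
\ell=\min\{t^{-1/\al},(\la t)^{1/2}\},\qquad \la'=\la t/\ell^2,\qquad \widetilde\Phi=t\ell^\al\,\Phi\,1_{\{\ell/m\le|\ka|\le\ell m\}} .
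\end{equation}
Either $\la'=1$ and $t\ell^\al\le1$, or $t\ell^\al=1$ and $\ell/m\le1/\la'$. In both cases $(\la',\widetilde\Phi)$ is admissible.

\subsection{Damping and transport}
The next two lemmas are proved in appendix \ref{ap:A}. The first says that a moment is strongly damped unless its points form neutral clusters.

\begin{lemma}\label{lem:damp}
Fix the charges $e_1,\dots,e_n$. There are $c,r_*,\la_*>0$ with the following property, for $\la\ge\la_*$ and $r_*\le r\le\la^{1/2}$. If a subset of the points $x_i$ has nonzero total charge and lies at distance at least $r$ from the other points, then $V\ge cr^\al$.
\end{lemma}

Given a pairing with $\nu=n/2$ pairs, let $X\in\RR^{\nu d}$ be the midpoints of the pairs and $a\in\RR^{\nu d}$ their differences. Denote by $\widehat\rho(a,\xi)$ the Fourier transform in $X$. Equation \eqref{eq:moment} becomes
\begin{equation}\label{eq:transport}
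(\partial_z+\bv\cdot\nabla_a)\widehat\rho=-\widehat{V\rho},\qquad 0\le V\le C|a|^\al,
\end{equation}
where $\bv=\la(\xi_l/\beta_l)_{l\le\nu}$ and $\beta_l$ is the wavenumber of the $l$th pair. The second lemma says that fast components spend little time at small $a$.

\begin{lemma}\label{lem:trans}
Let $\rho$ solve \eqref{eq:transport} in $L^2$ on an interval $I$ of length $\tau$, and put $D=\int_I\|V^{1/2}\rho\|^2dz$. For $r>0$, $R\ge1$ and $v_*\ge2Rr/\tau$,
\[
\int_I\big\|1_{\{|a|\le r,\ |\bv|\ge v_*\}}\widehat\rho\,\big\|^2dz\le\frac CR\int_I\|\rho\|^2dz+C\Big(\frac{Rr}{v_*}\Big)^2(Rr)^\al D .
\]
\end{lemma}

\subsection{The matrix elements}
Scattering spreads a wave over a region of phase space of volume $\la^d$. We now show that it does so evenly, in the sense of all moments.

\begin{proposition}\label{prop:nash}
For $\eta>0$ and $p<\infty$ there is $C$ such that, for all $\varphi,\psi\in L^2$ and $\eta\le z\le1$,
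\[
\|\br{\varphi,U(z,0)\psi}\|_p\le C\la^{-d/2}\|\varphi\|\,\|\psi\| .
\]
\end{proposition}

\begin{proof}
Since $U$ is unitary we may assume that $\la$ is large. Let $p=2\nu$ and $\|\varphi\|=\|\psi\|=1$. Let $\rho(z,x,y)$ be the moment with $\nu$ factors $U\psi$ at the points $x$ and $\nu$ conjugate factors at the points $y$. The function $E(z)=\|\rho(z)\|^2$ is decreasing and at most one.

Consider an interval $I=[z,z+\tau]$, where $\la^{-\al/(2+\al)}\le\tau\le\tau_0$ and $\tau_0$ is a small constant. Put $r=\tau^{-1/\al}\le\la^{1/2}$. By \eqref{eq:energy}, $2D=E(z)-E(z+\tau)$.

Suppose that $|x-\pi y|>r$ for every permutation $\pi$. Join any two of the $2\nu$ points that are closer than $r/(2\nu^{3/2})$. Some connected component contains unequal numbers of $x$'s and $y$'s, since otherwise we could match the points within the components. Lemma \ref{lem:damp} gives $V\ge c/\tau$ at such configurations. Since $\rho$ is symmetric in $y$, we obtain, with $a=x-y$,
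\[
\int_IE\le\nu!\int_I\|1_{\{|a|\le r\}}\rho\|^2+C\tau D .
\]
Apply Lemma \ref{lem:trans} with $v_*=2Rr/\tau$. The remaining set $\{|a|\le r,\ \la|\xi|\le v_*\}$ has volume $C_R(\la\tau^{1+2/\al})^{-\nu d}$, and $|\widehat\rho|\le1$ by the Cauchy-Schwarz inequality. Therefore
\[
\int_I\|1_{\{|a|\le r\}}\rho\|^2\le\frac CR\int_IE+C_R\tau D+C_R\,\tau\,(\la\tau^{1+2/\al})^{-\nu d}.
\]
Fix $R$ so large that the first term can be absorbed, and use $\int_IE\ge\tau E(z+\tau)$. We find a constant $\theta<1$ such that
\begin{equation}\label{eq:step}
E(z+\tau)\le\theta E(z)+C(\la\tau^{1+2/\al})^{-\nu d}.
\end{equation}

Choose $q<1$ so that $\gamma=q^{(1+2/\al)\nu d}>\theta$. Let $\tau_j=q^{j-1}\tau_1$, with $\tau_1\le\tau_0$ and $\sum_j\tau_j\le\eta/2$. Let $J$ be the last index with $\tau_J\ge\la^{-\al/(2+\al)}$, so that $\gamma^J\le C\la^{-\nu d}$. Applying \eqref{eq:step} on consecutive intervals of lengths $\tau_J,\dots,\tau_1$ gives
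\[
E(\eta/2)\le\theta^J+C\la^{-\nu d}\sum_{j\ge0}(\theta/\gamma)^j\le C\la^{-\nu d}.
\]
The same bound holds for the moment $\widetilde\rho$ of $U(z,z/2)^*\varphi$. By independence, $\EE|\br{\varphi,U(z,0)\psi}|^{2\nu}=\br{\widetilde\rho,\rho(z/2)}\le C\la^{-\nu d}$.
\end{proof}

\subsection{Wave packets}
A \emph{packet} with center $(x_0,k_0)$ and width $r\in[1,\la]$ is a function $r^{-d/2}\theta((x-x_0)/r)e^{ik_0\cdot x}$, where $\theta$ belongs to a fixed bounded subset of the Schwartz space. Write $B=B^<+B^>$, where the two independent fields contain the frequencies $|\ka|\le1$ and $|\ka|>1$. Let $U^<$ be the propagator driven by $B^<$. Its spectrum is admissible.

\begin{proposition}\label{prop:packet}
Let $\eta\le z\le1$ and $2\le p<\infty$, and write $U=U(z,0)$. For packets $\psi$ and $\varphi$ with centers $(x_0,k_0)$ and $(x_1,k_1)$, and for every $M$,
\begin{equation}\label{eq:low}
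\|\br{\varphi,U^<\psi}\|_p\le C_M\la^{-d/2}\Big(1+|k_1-k_0|+\frac{|x_1-x_0-\la zk_0|}{\la}\Big)^{-M}.
\end{equation}
Moreover, for any finite families $\varphi_i,\psi_i\in L^2$,
\begin{equation}\label{eq:high}
\Big\|\sum_i\br{\varphi_i,U\psi_i}\Big\|_p^2\le C\,\EE'\Big\|\sum_i\br{T_{Y,K}^*\varphi_i,U^<\psi_i}\Big\|_p^2 .
\end{equation}
Here $\EE'$ averages over an auxiliary random shift $(Y,K)$, and $(Y/\la,K)$ is tight uniformly over admissible pairs.
\end{proposition}

\begin{proof}
Let $\Theta$ be the quantity in parentheses in \eqref{eq:low}. By Proposition \ref{prop:nash} we may assume that it is large. Write $U^<=U_2U_1$, splitting at range $z/2$. At that range, the centers of the freely propagated packets differ by at least $c\Theta$ in one of the coordinates of $(x/\la,k)$. Let $\Pi$ be the spectral projection of that coordinate, a position or a momentum operator, on the interval of radius $c\Theta/2$ about the center of the propagated $\psi$.

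In the medium $B^<$, the variables $Y/\la$ and $K_z$ in \eqref{eq:second} have bounded moments of all orders. Hence the means of $\|(1-\Pi)U_1\psi\|^2$ and $\|\Pi U_2^*\varphi\|^2$ are $O(\Theta^{-M})$ for every $M$. These variables are bounded, so the same holds for their $L^p$ norms. Now
\[
\br{\varphi,U^<\psi}=\br{\Pi U_2^*\varphi,U_1\psi}+\br{\varphi,U_2(1-\Pi)U_1\psi}.
\]
Apply Proposition \ref{prop:nash} to the first term conditionally on $U_2$, and to the second conditionally on $U_1$. This proves \eqref{eq:low}.

For \eqref{eq:high}, condition on $B^<$ and put $\Lambda=\int_{|\ka|>1}\widetilde\Phi\le C$. Iterating the Duhamel formula in $B^>$ gives the Wiener chaos expansion $\sum_hG_h$ of $G=\sum_i\br{\varphi_i,U\psi_i}$. The conditional second moment of $G_h$ is
\[
e^{-\Lambda z}\int_{s_1<\dots<s_h}\int_{|\ka_l|>1}\Big|\sum_i\br{\varphi_i,U^<(z,s_h)e^{i\ka_h\cdot x}\cdots e^{i\ka_1\cdot x}U^<(s_1,0)\psi_i}\Big|^2\prod_l\widetilde\Phi(\ka_l)\,d\ka_l\,ds_l .
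\]
Nelson's hypercontractive inequality \cite[Chapter 5]{Ja} states that $\|G\|_p^2\le\sum_h(p-1)^h\|G_h\|_2^2$. We apply it conditionally, take the $L^{p/2}$ norm in $B^<$, and bring this norm inside the integrals by Minkowski's inequality.

For fixed $(s_l,\ka_l)$, \eqref{eq:gal} shows that the product of operators has, up to a phase, the law of $T_{Y,K}U^<$, with $K=\sum\ka_l$ and $Y=\la\sum(z-s_l)\ka_l$. This gives \eqref{eq:high} with $C=e^{(p-2)\Lambda z}$, where the points $(s_l,\ka_l)$ form a Poisson process of intensity $(p-1)\widetilde\Phi1_{\{|\ka|>1\}}$. This intensity is dominated by a fixed finite measure, which gives the tightness.
\end{proof}

We return to the medium \eqref{eq:cov}.

\begin{corollary}\label{cor:bounds}
Let $p<\infty$ and $\eta>0$.
\begin{enumerate}
\item[(a)] For a packet $\psi$ and $\eta\le z\le1$, we have $\|U(z,0)\psi(x)\|_p\le\la^{-d/2}\omega(x/\la)$, with $\omega$ bounded in $L^2\cap L^\infty$. In particular, $\EE\int|U(z,0)\psi|^4dx\le C\la^{-d}$.
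\item[(b)] Theorem \ref{th:gauss}(i) holds. For each $\eps>0$, $u_j(1,x)$ is within $\eps$, in $L^p$, of a sum of at most $C_\eps$ terms $\la^{d/2}\br{\varphi,U_j(1,0)\psi}$, with $\varphi$ and $\psi$ packets.
\item[(c)] For a Gaussian packet $\psi$ of width one and $1/\la\le t\le1$, we have $\EE\int|U(t,0)\psi|^4dx\le C(\la t)^{-d}$.
\end{enumerate}
\end{corollary}

\begin{proof}
A smooth partition of unity in the Fourier variable writes $\delta_x=\sum_{k\in\mathbb Z^d}\varphi_{x,k}$, with packets of width one centered at $(x,k)$. Summing \eqref{eq:low} over $k$ and using \eqref{eq:high} gives (a), with $\omega^2$ the convolution of $C\br{\cdot}^{-M}$ with a probability measure.

A broad beam is a sum $\la^{d/2}\sum_{h\in\mathbb Z^d}\psi_h$ of packets of width $\la$ centered at $(\la h,0)$. A narrow beam is a single term with $h=0$ and width one. For any finite set $\mathcal A$ of indices, Proposition \ref{prop:packet} gives
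\[
\Big\|\sum_{(k,h)\in\mathcal A}\la^{d/2}\br{\varphi_{x,k},U\psi_h}\Big\|_p^2\le C\,\EE'\Big[\sum_{(k,h)\in\mathcal A}\Big(1+|k-K|+\Big|\frac{x-Y}\la-h\Big|\Big)^{-M}\Big]^2 .
\]
The right side is bounded. By tightness, it is uniformly small when $\mathcal A$ avoids a large ball about $(0,x/\la)$. This proves (b) at $z=1$. A plane wave is unchanged by the rescaling \eqref{eq:rescale}, which gives the bound at all ranges.

In (c), the rescaled packet has width $b=1/\ell\le1$. It is a sum of packets of width one with centers $(x_0,k_0+k)$, $k\in\mathbb Z^d$, and coefficients $O(b^{d/2}\br{bk}^{-M})$. By \eqref{eq:low},
\[
\|U^<\psi(x)\|_p\le C(b/\la')^{d/2}\big\langle b\,(x-x_0-\la'k_0)/\la'\big\rangle^{-M}.
\]
Then \eqref{eq:high} gives $\EE\int|U\psi|^4\le C(b/\la')^d$. In the original units the bound is $C(\ell^2\la')^{-d}=C(\la t)^{-d}$.
\end{proof}

\section{The Gaussian summation rule}\label{sec:gauss}

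We now prove Theorem \ref{th:gauss}(ii). By Corollary \ref{cor:bounds}(b) and H\"older's inequality, it suffices to show that, uniformly over packets,
\begin{equation}\label{eq:goal}
\EE\prod_{i=1}^nG_i-\sum_\pi\prod_{\{i,l\}\in\pi}\EE[G_iG_l]=o(\la^{-nd/2}),
\end{equation}
where $G_i$ is $\br{\varphi_i,U_{j_i}(1,0)\psi_i}$ or its conjugate.

Let $w_i(z)$ be $U_{j_i}(z,0)\psi_i$, conjugated when $G_i$ is, and let $\rho=\EE\prod w_i$. For a pairing $\pi$, let $\rho^\pi=\prod_{\{i,l\}\in\pi}\EE[w_iw_l]$. It solves \eqref{eq:moment} with $V$ replaced by $V^\pi=\sum_lg_l^2\Psi_m(a_l)$, where $g_l$ is the coupling of the $l$th pair. Define
\[
\tn{f}^2=\la^{nd/2}\int_{1/3}^{2/3}\|f(z)\|^2dz .
\]
If $w_i'$ denote the solutions in an independent copy of the medium, then $\|\rho\|^2=\EE\prod_i\br{w_i',w_i}$. Proposition \ref{prop:nash}, applied conditionally on the copy, gives $\|\rho(1/3)\|^2\le C\la^{-nd/2}$. The case $n=2$ gives the same bound for $\rho^\pi$. By \eqref{eq:energy},
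\begin{equation}\label{eq:apriori}
\tn\rho+\tn{V^{1/2}\rho}+\tn{\rho^\pi}+\tn{(V^\pi)^{1/2}\rho^\pi}\le C .
\end{equation}
The main step is to prove
\begin{equation}\label{eq:strong}
\tn{\rho-\textstyle\sum_\pi\rho^\pi}\longrightarrow0 .
\end{equation}

\subsection{Concentration near the pairings}
Fix a large $r$, and join any two points that are within distance $r$. By Corollary \ref{cor:bounds}(a), $|\rho|$ and $|\rho^\pi|$ are at most $\la^{-nd/2}\prod_i\omega_i(x_i/\la)$. Hence the configurations with $h$ connected components contribute at most $C_r\la^{(h-n/2)d}$ to $\tn\rho^2$ and to $\tn{\rho^\pi}^2$. This tends to zero if $h<n/2$.

If $h\ge n/2$, then either some point is isolated or all the components are pairs. If there is an isolated point or a charged pair, Lemma \ref{lem:damp} gives $V\ge cr^\al$, and by \eqref{eq:apriori} the contribution to $\tn\rho^2$ is $O(r^{-\al})$. All other configurations belong to one of the sets $D_\pi=\{|a|\le nr\}$, where $a$ denotes the differences in the pairing $\pi$.

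In the same way, $V^\pi\ge cr^\al$ outside $D_\pi$. For $\pi\ne\pi'$, the configurations in $D_\pi\cap D_{\pi'}$ have fewer than $n/2$ components at scale $nr$. Therefore
\begin{equation}\label{eq:conc}
\tn{1_{(\cup D_\pi)^c}\,\rho}+\tn{1_{D_\pi^c}\,\rho^\pi}+\tn{1_{D_\pi}\,\rho^{\pi'}}\le Cr^{-\al/2}+o(1).
\end{equation}
To prove \eqref{eq:strong}, it remains to show that $\tn{1_{D_\pi}(\rho-\rho^\pi)}\to0$ for fixed $r$ and $\pi$.

\subsection{Self-averaging}
By Lemma \ref{lem:trans} and \eqref{eq:apriori}, the frequencies $|\bv|\ge v_*$ contribute at most $C/R+C(Rr)^{2+\al}/v_*^2$ to the square of this norm. This is small if we choose first $R$ and then $v_*$ large.

The remaining set $\{|a|\le nr,\ |\bv|\le v_*\}$ has volume $O(\la^{-nd/2})$. It is thus enough to show that $\widehat\rho-\widehat\rho^{\,\pi}\to0$ uniformly on it. For each pair $\{i,l\}$, with $\epsilon_i=1$, define the bounded random variable
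\[
\chi_z(a,\xi)=\int w_i(z,X+a/2)\,w_l(z,X-a/2)\,e^{-i\xi\cdot X}dX,\qquad a,\xi\in\RR^d .
\]
Then $\widehat\rho$ is the mean of the product of these variables, and $\widehat\rho^{\,\pi}$ is the product of their means. So we need only show that their variances tend to zero.

Along the line $a_s=a-\la(z-s)\xi/\beta$, It\^o's formula gives $d\chi_s=-g^2\Psi_m(a_s)\chi_s\,ds$ plus a martingale. Calculating the bracket of the martingale, we obtain
\[
{\rm Var}\,\chi_z(a,\xi)\le2g^2\int_0^zds\int d\ka\,\Phi(\ka)(1-\cos\ka\cdot a_s)\,\EE|\chi_s(a_s,\xi-\ka)|^2 .
\]
Here $a_s$ stays bounded. The regions $s\le\eta$ and $|\ka|\le\eta$ contribute $O(\eta+\eta^{2-\al})$. In the rest, $\Phi\le C\eta^{-d-\al}$, and Plancherel's identity with Corollary \ref{cor:bounds}(a) gives
\[
\int\EE|\chi_s(a_s,\ka)|^2d\ka=(2\pi)^d\int\EE\,|w_i(s,X+a_s/2)|^2|w_l(s,X-a_s/2)|^2dX\le C_\eta\la^{-d}.
\]
Letting $\la\to\infty$ and then $\eta\to0$ proves \eqref{eq:strong}.

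\subsection{Conclusion}
Define $\widetilde\rho$ and $\widetilde\rho^{\,\pi}$ in the same way from the backward solutions $U_{j_i}(1,z)^*\varphi_i$. They satisfy \eqref{eq:apriori}--\eqref{eq:conc}. By independence, for every $z$,
\[
\EE\prod_iG_i=\br{\widetilde\rho(z),\rho(z)},\qquad\prod_{\{i,l\}\in\pi}\EE[G_iG_l]=\br{\widetilde\rho^{\,\pi}(z),\rho^\pi(z)} .
\]
Average over $z\in[1/3,2/3]$ and substitute \eqref{eq:strong} on both sides of the first inner product. The terms $\br{\widetilde\rho^{\,\pi},\rho^{\pi'}}$ with $\pi\ne\pi'$ are negligible by \eqref{eq:conc}. This proves \eqref{eq:goal} and Theorem \ref{th:gauss}. \qed

\section{The fourth moments}\label{sec:fourth}

We now prove Theorem \ref{th:sat}. Its hypotheses are equivalent to $1<\al<2$ and $d>4-2\al$.

\subsection{The reduced equation}
For a plane wave, $\mathcal M(z,a,b)=\EE[u(a+b)u(0)\bar u(a)\bar u(b)]$ satisfies
\begin{equation}\label{eq:four}
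\partial_z\mathcal M=i\la\nabla_a\cdot\nabla_b\mathcal M-F_m\mathcal M,\qquad F_m=2\int(1-\cos\ka\cdot a)(1-\cos\ka\cdot b)\Phi_m(\ka)\,d\ka .
\end{equation}
The same equation holds for $\int\EE[u_1(X+a+b)u_2(X)\bar u_3(X+a)\bar u_4(X+b)]\,dX$, where the $u_i$ are any four solutions with Schwartz data. Replacing $\Phi_m$ by $\Phi$ gives
\[
F=2\Psi(b)-J,\qquad J(a,b)=\Psi(a+b)+\Psi(a-b)-2\Psi(a).
\]

Let $\cW$ be the algebra of Fourier transforms of finite complex measures on $\RR^{2d}$. Its norm $\|\cdot\|_\cW$ is the total variation, which is invariant under dilations. Since $F_m\in\cW$, equation \eqref{eq:four} generates a strongly continuous semigroup on $\cW$. Denote by $\cH_t(G)$ the value at $a=b=0$ and range $t$ of the solution with initial condition $G$. Then $S+1=\cH_1(1)$, and $\cH_t$ is invariant under the exchange of $a$ and $b$. We also use the weighted norms $[G]_r=\|\br{b/r}^{d+2}G\|_\cW$.

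\begin{lemma}\label{lem:cost}
Let $0<t\le1$.
\begin{enumerate}
\item[(i)] We have $|\cH_t(G)|\le C\|G\|_\cW$. For fixed $\la$, the function $\cH_1(e^{i\xi\cdot a+iq\cdot b})$ is continuous at $\xi=q=0$, uniformly in $m$.
\item[(ii)] Suppose that $G$ vanishes for $|a|>A$, where $A\ge r\ge1$, and that $t\ge1/2$ or $r=1$. Then
\[
|\cH_t(G)|\le C\min\{1,(A/\la t)^d\}\,[G]_r .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u^k=U(t,0)e^{ik\cdot x}$. Then $\cH_t(e^{i\xi\cdot a+iq\cdot b})=\EE[u^{\xi+q}u^0\bar u^q\bar u^\xi]$, evaluated at $x=0$. This is bounded, by \eqref{eq:gal} and Corollary \ref{cor:bounds}(b). The second moment at $x=0$ is
\[
\EE[u^k\bar u^0]=\exp\Big(-\frac{i\la t|k|^2}2-\int_0^t\Psi_m(\la sk)\,ds\Big).
\]
So $\|u^k-u^0\|_2\to0$ as $k\to0$, uniformly in $m$, and H\"older's inequality completes the proof of (i).

Next take four normalized Gaussian packets $\psi_1,\dots,\psi_4$ of width $\varrho$, with centers $(a_0+b_0,\xi+q)$, $(0,0)$, $(a_0,q)$ and $(b_0,\xi)$. A direct calculation gives
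\[
\int\psi_1(X+a+b)\psi_2(X)\bar\psi_3(X+a)\bar\psi_4(X+b)\,dX=c\varrho^{-d}\,\gamma\,e^{i\xi\cdot a+iq\cdot b},\qquad
\gamma=e^{-(|a-a_0|^2+|b-b_0|^2)/2\varrho^2}.
\]
H\"older's inequality and Corollary \ref{cor:bounds}(a),(c) then yield
\[
|\cH_t(\gamma e^{i\xi\cdot a+iq\cdot b})|\le C(\varrho/\la t)^d,
\]
provided $\varrho\ge1$, and either $t\ge1/2$ or $\varrho=1$. When $\varrho>\la t$ this bound follows from (i) instead.

If $G$ is supported in the ball of radius $\varrho$ about $(a_0,b_0)$, then $\|G/\gamma\|_\cW\le C\|G\|_\cW$. Hence $|\cH_t(G)|\le C(\varrho/\la t)^d\|G\|_\cW$. For $t\ge1/2$, statement (ii) follows by a dyadic decomposition in $|b|/r$. For $r=1$, it follows from a partition of unity by unit balls. The bound by $C[G]_r$ is part (i).
\end{proof}

\subsection{The trial functions}
For a trial function $P_s$, let $\cE_s=(\partial_s-i\la\nabla_a\cdot\nabla_b+F)P_s$ be its residual. Duhamel's formula gives
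\begin{equation}\label{eq:duhamel}
\cH_{T-s'}(P_{s'})=\cH_{T-s''}(P_{s''})-\int_{s'}^{s''}\cH_{T-s}(\cE_s)\,ds+o_m(1),
\end{equation}
where $o_m(1)\to0$ as $m\to\infty$ with everything else fixed. The last term comes from $(F_m-F)P_s$. Each trial function below is a sum $P'+P''$, with $\br b^3P'$ and $\br a^3P''$ bounded in $\cW$ on the interval where it is used; see appendix \ref{ap:B}. Hence
\[
\|(F_m-F)P_s\|_\cW\le C\int(\Phi-\Phi_m)\min\{1,|\ka|^2\}\,d\ka\longrightarrow0 .
\]

At range $s$ the decoherence length is $r=s^{-1/\al}$, and the waves have spread over the distance $L=\la s^{1+1/\al}$. These two lengths are equal at $s_0=\la^{-\al/(2+\al)}$, with common value $r_0=\la^{1/(2+\al)}$. We use three trial functions,
\[
P^{\rm I}_s=e^{-sF^\flat},\qquad P^{\rm II}_s=e^{-2s\Psi(b)}(1+sQ_L),\qquad P^{\rm III}_s=e^{-2s\Psi(b)} .
\]
Here
\[
F^\flat=2\Psi(a)+2\Psi(b)-\Psi^\flat(a+b)-\Psi^\flat(a-b),\qquad Q_L=\vartheta(a/L)\;b\cdot\nabla^2\Psi(a)\,b .
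\]
The function $\Psi^\flat$ is smooth, even, and equal to $\Psi$ outside the unit ball. The smooth cutoff $\vartheta$ vanishes for $|a|\le1$ and equals one for $|a|\ge2$.

The first trial function describes a phase screen, and applies for $s\le s_0$. For larger $s$ the fourth moment splits into the two Gaussian pairings. The second function is one of these pairings, with its correction due to refraction by large scales. The third has residual $-JP^{\rm III}$.

Call $f(b)$ \emph{rapidly decreasing} if $\br b^Mf\in\cW$ for all $M$. Put $\mu(A)=\min\{1,(A/\la)^d\}$. The following estimates are derived from Lemma \ref{lem:cost} in appendix \ref{ap:B}.

\begin{lemma}\label{lem:res}
For $1/2\le t\le1$,
\begin{align}
|\cH_t(\cE^{\rm I}_s)|&\le C(1+\la s)\mu(r)+Cs^{1-1/\al}\la^{\al-2},&&0<s\le s_0,\label{eq:rI}\\
|\cH_t(P^{\rm I}_{s_0})-2\cH_t(P^{\rm II}_{s_0})|&\le C(r_0/\la)^{4-2\al},\label{eq:match}\\
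|\cH_t(\cE^{\rm II}_s)|&\le Cs^{1-\al}\la^{\al-2},&&s_0\le s\le1/2.\label{eq:rII}
\end{align}
For rapidly decreasing $f$, $0<t\le1$, $\ka\in\RR^d$ and $\eps>0$,
\begin{align}
|\cH_t(e^{i\ka\cdot a}Jf)|&\le C_f\min\{1,(\la t)^{\al-2}\},\label{eq:rIII}\\
\la^{2-\al}|\cH_t((J-Q_{\eps\la})f)|&\le C_f\,t^{-d}\big(\eps^{d+\al-2}+o(1)\big),\qquad\la\to\infty .\label{eq:rIV}
\end{align}
The constant $C_f$ depends on finitely many of the norms $\|\br b^Mf\|_\cW$.
\end{lemma}

\subsection{The short ranges}
In the rest of this section $m\to\infty$ before $\la\to\infty$, and we omit the terms $o_m(1)$.

The function $e^{-sF}$ is a dilate of $e^{-F}\in\cW$. Its Fourier measure has total mass one and fixed total variation, and it concentrates at the origin as $s\to0$. Also $e^{s(F-F^\flat)}\to1$ in $\cW$. By Lemma \ref{lem:cost}(i) we can choose $s_1\le1/\la$, independent of $m$, such that
\[
|S+1-\cH_1(P^{\rm I}_{s_1})|\le1/\la .
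\]
We apply \eqref{eq:duhamel} with $T=1+s_1$.

Let $d'=\min\{d,2\}$. Using both $\mu(r)\le r/\la$ and $\mu(r)\le(r/\la)^{d'}$, we find that the integral of \eqref{eq:rI} over $(0,s_0)$ is at most
\[
C\la^{-1}+Cr_0^{2-\al}(r_0/\la)^{d'}+Cs_0^{2-1/\al}\la^{\al-2}.
\]
The middle term is $o(\la^{\al-2})$ exactly when $\al^2+(1+d')\al+d'-6>0$. This holds for $\al>1$ if $d'=2$, and for $\al>3/2$ if $d'=1$. The other two terms are $o(\la^{\al-2})$ as well. So is the right side of \eqref{eq:match}, because $r_0/\la=\la^{-(1+\al)/(2+\al)}$ and $2(1+\al)>2+\al$.

Fix a small $\delta>0$. We integrate \eqref{eq:rII} over $(s_0,\delta)$, and then use $P^{\rm III}$ on $(\delta,T)$. The result is
\begin{align}
S+1=2&+2\int_\delta^T\cH_{T-s}\big(Je^{-2s\Psi(b)}\big)\,ds+2\delta\,\cH_{T-\delta}\big(Q_{L(\delta)}e^{-2\delta\Psi(b)}\big)\nonumber\\
&+O(\delta^{2-\al}\la^{\al-2})+o(\la^{\al-2}).\label{eq:almost}
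\end{align}

\subsection{The refractive term}
Fix $K\in\RR^d$ and $f(b)=b_ib_le^{-2s\Psi(b)}$, with $s\ge\delta$. The trial function $e^{iK\cdot a/\la}f_\tau(b)$, where
\[
f_\tau(b)=f(b-\tau K)\exp\Big[-2\int_0^\tau\Psi(b-\tau'K)\,d\tau'\Big],
\]
has residual $-Je^{iK\cdot a/\la}f_\tau$. The functions $f_\tau$ are rapidly decreasing, uniformly for $\tau\le1$. By \eqref{eq:duhamel} and \eqref{eq:rIII},
\begin{equation}\label{eq:weak}
\cH_t(e^{iK\cdot a/\la}f)\longrightarrow f(-tK)\exp\Big[-\frac{2t|tK|^\al}{1+\al}\Big],
\end{equation}
uniformly in $s\in[\delta,2]$ and $t\le1$.

By homogeneity, $\la^{2-\al}Q_{\eps\la}=b\cdot\Gamma_\eps(a/\la)\,b$, with $\Gamma_\eps(y)=\vartheta(y/\eps)\nabla^2\Psi(y)$. This matrix is a symbol of negative order, so $\Gamma_\eps(y)=\int e^{iK\cdot y}\widehat\Gamma_\eps(K)\,dK$ with $\widehat\Gamma_\eps$ integrable. Lemma \ref{lem:cost}(i), \eqref{eq:weak} and dominated convergence give
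\begin{equation}\label{eq:Qlim}
\la^{2-\al}\cH_t\big(Q_{\eps\la}e^{-2s\Psi(b)}\big)\longrightarrow t^2\int K\cdot\widehat\Gamma_\eps(K)K\;e^{-\zeta|K|^\al}dK,\qquad\zeta=2t^\al\Big(s+\frac t{1+\al}\Big).
\end{equation}

By Parseval's identity, the last integral is the pairing of $\Gamma_\eps$ with minus the Hessian of a symmetric stable density. That Hessian is bounded and integrable, and $|\Gamma_\eps(y)|\le C|y|^{\al-2}$. Thus the integral is bounded uniformly in $\eps$ when $\zeta$ is of order one. It follows that the term with $Q_{L(\delta)}$ in \eqref{eq:almost} is $O(\delta\la^{\al-2})+o(\la^{\al-2})$.

As $\eps\to0$, the pairing converges to that with $\nabla^2\Psi$, whose Fourier density is $K\otimes K\,\Phi(K)$. We combine this with \eqref{eq:rIV}, put $s=T-t$, and recall that $T\to1$. For each $t\in(0,1-\delta)$,
\[
\la^{2-\al}\cH_t\big(Je^{-2s\Psi(b)}\big)\longrightarrow t^2\int\Phi(K)|K|^4\exp\Big[-2|tK|^\al\Big(1-\frac{\al t}{1+\al}\Big)\Big]dK .
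\]
After the substitution $K\mapsto K/t$, the right side is the integrand in \eqref{eq:v}. By \eqref{eq:rIII}, the left side is bounded by $C_\delta t^{\al-2}$, which is integrable because $\al>1$. We multiply \eqref{eq:almost} by $\la^{2-\al}$, let $\la\to\infty$, and finally let $\delta\to0$. This proves Theorem \ref{th:sat}. \qed

\section{Summary}\label{sec:sum}

We have described the long range statistics of the It\^o-Schr\"odinger system in a fixed medium with a power-law spectrum. In every dimension and for every $0<\al<2$, the moments of the mode amplitudes remain bounded and satisfy the Gaussian summation rule in the limit. Different modes become independent. The proof rests on Proposition \ref{prop:nash}, which bounds the moments of every matrix element of the propagator by those of an evenly spread wave.

The first correction to the scintillation index is of order $\la^{\al-2}$. It is due to scales comparable to the spread of the beam, and it enters twice, once for each Gaussian pairing. For Kolmogorov turbulence it gives the saturation law \eqref{eq:law}.

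We have taken the It\^o-Schr\"odinger system as the model, at a single frequency, and have not estimated its accuracy as an approximation of the wave equation at these ranges. The rate in Theorem \ref{th:sat} is expected to hold also for $d=1$ and $1<\al\le3/2$, but our estimates at short range do not reach that case. The corrections to the higher intensity moments predicted in \cite{Da} are also not proved here.

\appendix

\section{The damping and transport estimates}\label{ap:A}

\begin{proof}[Proof of Lemma \ref{lem:damp}]
Let $e\ne0$ be the charge of the subset. Take a smooth $\theta$ supported in the unit ball with $\theta(0)=1$, and put
\[
f(x)=1-\prod_i\big(1-\theta((x-x_i)/r)\big),
\]
where the product is over the subset. Then $f=1$ on the subset, $f=0$ at the other points, and $|\widehat f(\ka)|\le C_Mr^d\br{r\ka}^{-M}$. With $\Sigma(\ka)=\sum_ie_ie^{i\ka\cdot x_i}$, we have
\[
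e=\sum_ie_if(x_i)=(2\pi)^{-d}\int\widehat f(\ka)\Sigma(\ka)\,d\ka .
\]
The frequencies $|\ka|\le\la^{-2/3}$ and $|\ka|\ge1$ contribute $O(\la^{-d/6}+r^{-1})$. This is less than $|e|/2$ if $\la_*$ and $r_*$ are large. The spectrum equals $\Phi$ at all other frequencies, so the Cauchy-Schwarz inequality gives
\[
|e|^2\le CV\int|\widehat f(\ka)|^2|\ka|^{d+\al}d\ka\le CVr^{-\al}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trans}]
Fix $\xi$ with $|\bv|\ge v_*$, and put $h=Rr/|\bv|\le\tau/2$. Let $G=1_{\{|a|\le(R+1)r\}}V\rho$, so that $\int_I\|G\|^2\le C(Rr)^\al D$. For $z$ in the first half of $I$, $|a|\le r$ and $0\le s\le h$, we integrate \eqref{eq:transport} along a characteristic and obtain
\[
|\widehat\rho(z,a,\xi)|^2\le2|\widehat\rho(z+s,a+s\bv,\xi)|^2+2h\int_0^h|\widehat G(z+s',a+s'\bv,\xi)|^2ds' .
\]
Average over $s\in[0,h]$ and integrate in $(z,a)$. For a given point $a'=a+s\bv$, the values of $s$ with $|a'-s\bv|\le r$ form an interval of length at most $2r/|\bv|=2h/R$. Hence the first term contributes at most $(4/R)\int_I\int|\widehat\rho|^2\,da\,dz$. The second contributes at most $2h^2\int_I\int|\widehat G|^2\,da\,dz$.

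For $z$ in the second half of $I$, we follow the characteristic backward. Integration in $\xi$ and the inequality $h\le Rr/v_*$ complete the proof.
\end{proof}

\section{The residuals of the trial functions}\label{ap:B}

We prove Lemma \ref{lem:res}, using two elementary facts about $\cW$.
\begin{itemize}
\item If $G$ is supported in $\{|a|\le A,\ |b|\le A'\}$ and $|\partial_a^i\partial_b^lG|\le\eps A^{-|i|}A'^{-|l|}$ for $|i|+|l|\le2d+1$, then $\|G\|_\cW\le C\eps$.
\item By dyadic decomposition, a function that is smooth away from zero and homogeneous of positive degree belongs locally to $\cW$. This applies to $\Psi$ and, since $\al>1$, to $\nabla\Psi$. In particular $e^{-2\Psi(b)}$ and its gradient are rapidly decreasing.
\end{itemize}
Given $r$, let $\chi_A(a)$, $A=r,2r,4r,\dots$, be a smooth dyadic partition of unity. The first function is supported in $|a|\le2r$, and the others in $A/2\le|a|\le2A$.

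\subsection{One pairing}
Let $r=1$ and let $f$ be rapidly decreasing. Then
\begin{equation}\label{eq:J}
[\chi_AJf]_1\le C_fA^{\al-2},\qquad\big[\chi_A\big(J-b\cdot\nabla^2\Psi(a)b\big)f\big]_1\le C_fA^{\al-4},
\end{equation}
where the second bound is for $A\ge2$. On $|b|\le|a|/2$, these bounds follow from the formula
\[
J=\int_{-1}^1(1-|\tau|)\;b\cdot\nabla^2\Psi(a+\tau b)\,b\;d\tau ,
\]
in which the term of third order in $b$ cancels by parity. Elsewhere $f$ is $O(A^{-M})$ in every weighted norm, while the local norms of $J$ grow only polynomially.

By Lemma \ref{lem:cost}(ii), the left side of \eqref{eq:rIII} is at most $C_f\sum_AA^{\al-2}\min\{1,(A/\la t)^d\}$. Since $d>2-\al$, this proves \eqref{eq:rIII}. For $J-Q_{\eps\la}$ we use the first bound in \eqref{eq:J} when $A\le4\eps\la$, together with the same bound for $Q_{\eps\la}$. We use the second bound for larger $A$. Summation gives \eqref{eq:rIV}.

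The second residual is
\[
\cE^{\rm II}_s=e^{-2s\Psi(b)}\big[Q_L-J+s\,\partial_sQ_L-sJQ_L\big]-i\la s\,\nabla_a\cdot\nabla_b\big(Q_Le^{-2s\Psi(b)}\big).
\]
We rescale \eqref{eq:J} by $r=s^{-1/\al}$, and use $r\le L=\la s/r$. For $A\le4L$, each term has $[\chi_A\,\cdot\,]_r\le Cr^2A^{\al-2}$. For $A>4L$ the term $\partial_sQ_L$ vanishes. The terms with $Q_L-J$, $sJQ_L$ and $\nabla_a\cdot\nabla_b$ then satisfy the same bound with the additional factors $(r/A)^2$, $(r/A)^{2-\al}$ and $L/A$, respectively. Hence, for all $A\ge r$,
\[
[\chi_A\cE^{\rm II}_s]_r\le Cr^2L^{2-\al}A^{2\al-4}.
\]
Since $d>4-2\al$, we have $\sum_AA^{2\al-4}\mu(A)\le C\la^{2\al-4}$. Also $r^2L^{2-\al}=s^{1-\al}\la^{2-\al}$. This proves \eqref{eq:rII}.

\subsection{The phase screen}
The functions in \eqref{eq:rI} and \eqref{eq:match} can be written as $\cH_t(G)$ with $G$ symmetric in $a$ and $b$. For \eqref{eq:match} we take
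\[
G=P^{\rm I}_{s_0}(a,b)-P^{\rm II}_{s_0}(a,b)-P^{\rm II}_{s_0}(b,a).
\]
Let $\phi=\phi_0(\br{b/r}/\br{a/r})$, where $\phi_0$ is smooth, $\phi_0(\tau)+\phi_0(1/\tau)=1$, and $\phi_0(\tau)=0$ for $\tau\ge2$. Then $\cH_t(G)=2\sum_A\cH_t(\phi\chi_AG)$, and $|b|\le CA$ on the support of $\phi\chi_A$.

We first describe $e^{-F}$, so that $r=1$. For bounded $A$ it belongs locally to $\cW$. For large $A$ we fix a small $\eps_0$ and split the support smoothly into two regions.
\begin{itemize}
\item In the region $|b|\le\eps_0|a|$, the function $J$ is smooth and of size $|b|^2A^{\al-2}$, with the corresponding bounds on its derivatives. Moreover $F\ge\Psi(b)$. A dyadic decomposition in $b$ shows that $e^{-F}$ is bounded in all the weighted norms, and that $e^{-F}-e^{-2\Psi(b)}(1+J)$ is $O(A^{2\al-4})$ in these norms.
\item In the region $|b|\ge\eps_0|a|/2$, we have $F\ge cA^\al$, because $F$ is homogeneous and is positive when $a,b\ne0$. On each unit ball, $F$ differs from a constant by a function of local norm $O(A^{\al-1})$. Hence $e^{-F}$ has norm $O(e^{-c'A^\al})$ in this region.
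\end{itemize}

The function $F-F^\flat$ is $O(1)$ in $\cW$ and is supported where $|a\pm b|\le1$. At $s=s_0$ we have $L=r$. Rescaling the estimates above and using \eqref{eq:J} gives
\[
[\phi\chi_AG]_r\le C(r/A)^{4-2\al}.
\]
Summing against $\mu(A)$ proves \eqref{eq:match}. The same calculation, at any $s$ and with $Q_r$ in place of $Q_L$, shows that $P^{\rm I}_s\in\cW$. It also gives the decomposition $P'+P''$ used in \eqref{eq:duhamel}. For the other trial functions we can take $P''=0$.

Finally,
\[
\cE^{\rm I}_s=\big[F-F^\flat+i\la s\,\nabla_a\cdot\nabla_bF^\flat-i\la s^2\,\nabla_aF^\flat\cdot\nabla_bF^\flat\big]e^{-sF^\flat}.
\]
The function $\nabla_a\cdot\nabla_bF^\flat=\Delta\Psi^\flat(a-b)-\Delta\Psi^\flat(a+b)$ is $O(1)$ in $\cW$, since $\Delta\Psi^\flat$ is a symbol of negative order. On the support of $\phi\chi_A$, the product $s\nabla_aF^\flat\cdot\nabla_bF^\flat$ has norm at most $CsA^{2\al-2}\le C(A/r)^{2\al-2}$. Thus the pieces with $A/r$ bounded, and those in the second region, have weighted norm at most $C(1+\la s)e^{-c(A/r)^\al}$.

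In the first region $F^\flat=F$. The factors $\nabla_aF$, $\nabla_bF$ and $\nabla_a\cdot\nabla_bF$ have sizes $|b|^2A^{\al-3}$, $|b|^{\al-1}$ and $|b|A^{\al-3}$. Altogether,
\[
[\phi\chi_A\cE^{\rm I}_s]_r\le C(1+\la s)e^{-c(A/r)^\al}+C\la s\,rA^{\al-3}.
\]
We sum against $\mu(A)$. The first term gives $C(1+\la s)\mu(r)$. If $d\ge2$ and $r\le\la$, the sum of the second term is dominated by $A\approx\la$ and is at most $Cs^{1-1/\al}\la^{\al-2}$. Otherwise it is dominated by $A=r$ and is at most $C\la s\,\mu(r)$. This proves \eqref{eq:rI}. \qed

\end{document}
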